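\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\tf}{\mathfrak t}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
\newcommand{\qf}{\mathfrak q}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Nm}{Nm}
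\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Cl}{Cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simultaneous equidistribution with a power saving]{Simultaneous equidistribution of toric periods with a power saving over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Embed a quadratic torus diagonally into $k$ inner forms of $\PGL_2$ over the function field of a curve over $\F_q$. Suppose that $q$ is odd and exceeds a constant depending only on $k$. For packets attached to maximal orders, we prove the simultaneous equidistribution conjecture of Michel and Venkatesh with a power saving in the discriminant, and their mixing conjecture, to all orders, with a power saving in the norms of the shifts. The base curve, the quaternion algebras and the level are arbitrary, and the continuous spectrum is included. The proof shows that the joint period, as a function of the shifts, is close to a short sum of characters.
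\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be an odd prime power and let $\Delta\in\F_q[t]$ be squarefree. Gau{\ss}' theory of binary quadratic forms carries over to forms of discriminant $\Delta$ over $\F_q[t]$. In geometric terms, a class of forms is a line bundle $L$ on the hyperelliptic curve $\pi:Y\to\mathbb P^1$ given by $y^2=\Delta$, and the role of its Heegner point is played by the rank two bundle $\pi_*L$. As the genus of $Y$ grows, these bundles equidistribute \cite[Theorem 1.1]{ST}. This counterpart of Duke's theorem \cite{Du} extends to every base curve and every quaternion algebra, because Waldspurger's formula expresses the Weyl sums through central $L$-values, and these are controlled by the Riemann Hypothesis.

\subsection{Simultaneous equidistribution}
Michel and Venkatesh \cite{MV} asked what happens when one ideal class is observed in several such problems at once. If the problems come from non-isomorphic quaternion algebras, the observations should become independent. This is the \emph{simultaneous equidistribution conjecture}. If they come from one algebra and differ by a shift in the class group, the same should hold unless the shift is represented by an ideal of small norm. This is the \emph{mixing conjecture}.

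Over $\Q$, the joinings theorem of Einsiedler and Lindenstrauss \cite{EL} leads to results without a rate when two fixed primes split \cite{ALMW,Kh}. Blomer and Brumley \cite{BB} treated the discrete spectrum of two distinct algebras under the Generalized Riemann Hypothesis (GRH), with the rate $(\log D)^{-1/4+\varepsilon}$. With Khayutin they proved mixing under GRH \cite{BBK}. With Radziwi{\l\l} they weakened the hypothesis of \cite{BB} to a narrow zero-free region and included the continuous spectrum \cite{BBR}, again with a rate that is at best logarithmic. A recent preprint of Kim \cite{Ki} treats mixing for all imaginary quadratic orders. As far as we know, neither conjecture has been proved with a power saving over any number field.

Over function fields one case is known. Shende and Tsimerman \cite{ST} reduced the mixing conjecture for two copies of $\PGL_2$ over $\F_q(t)$, at level one, to a bound for Betti numbers. Sawin \cite{Sa} proved this bound, which settles that case for $q>28^4$. In that setting there are no cusp forms, and the sets to be counted are intersections of two theta loci, which are described explicitly by symmetric powers of $Y$.

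In this paper we prove both conjectures with a power saving, for large $q$, over every base curve, for all quaternion algebras, at every level and for any number of factors. Here is a special case.

\medskip

\noindent{\sc Example.} Let $X$ be a curve over $\F_q$. Give the set of rank two bundles $V$ on $X$, up to twist by line bundles, the probability measure $\mu(V)$ proportional to $|{\rm Aut}(\mathbb PV)|^{-1}$. Fix such bundles $V_1,\dots,V_k$ with $k\ge2$. Let $\pi:Y\to X$ be a ramified double cover and put $\Cl=\Pic(Y)/\pi^*\Pic(X)$. Let $M_1,\dots,M_k\in\Cl$ satisfy the necessary condition that $\det V_j\otimes \Nm M_j^{-1}$ is independent of $j$ in $\Pic(X)/2$. Let $d$ be the least degree of an effective divisor representing some $M_i\otimes M_j^{-1}$ with $i\neq j$. Theorem \ref{thm2} below gives the following. \emph{If $q\ge q_0(k)$ is odd, then, with $\delta=\delta(k)>0$,}
\[
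\frac{|\{L\in\Cl:\ \pi_*(L\otimes M_j)=V_j\text{ for all }j\}|}{|\Cl|}=|\Pic(X)/2|^{k-1}\prod_{j=1}^k\mu(V_j)+O_{V_1,\dots,V_k}(q^{-\delta d}).
\]

\subsection{The conjectures of Michel--Venkatesh}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g_X$ over $\F_q$, with $q$ odd. Let $F$ be its function field and $\A$ its adele ring. For an algebraic group $\mathbf H$ we give $[\mathbf H]=\mathbf H(F)\backslash\mathbf H(\A)$ its invariant probability measure.

Let $E/F$ be a quadratic extension whose discriminant has norm $D=q^{2m}$. Discarding finitely many fields, we assume $m\geq1$, so that $E$ is the function field of a ramified double cover $\pi:Y\to X$. Put $\bT=({\rm Res}_{E/F}\mathbb G_m)/\mathbb G_m$.

Let $B_1,\dots,B_k$ be quaternion algebras over $F$, possibly split, with projective unit groups $\bG_j$, and put $\bG=\prod_j\bG_j$. An \emph{order} of $B_j$ is a locally free sheaf of $\cO_X$-algebras with generic fibre $B_j$. Fix maximal orders $\sO_j$. Let $\iota_j:E\to B_j$ be embeddings and let ${\rm g}=({\rm g}_j)\in\bG(\A)$ satisfy the optimality condition
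\begin{equation}\label{optimal}
\iota_j(\widehat\cO_E)\subset {\rm g}_j\widehat\sO_j{\rm g}_j^{-1}.
\end{equation}
The image of $[\bT]$ under $t\mapsto\iota(t){\rm g}$ is a \emph{diagonal packet} in $[\bG]$.

Let $\bG(\A)^+$ be the image of the elements of reduced norm one. For a bounded function $f$ on $[\bG]$, or on one of its factors, let $f^+$ be its orthogonal projection to the $\bG(\A)^+$-invariant functions. This is a conditional expectation. On one factor it equals $\sum_\eta\langle f,\eta\circ\Nrd\rangle\,\eta\circ\Nrd$, where $\eta$ runs over the idele class characters with $\eta^2=1$. Finally, for $s\in\bT(\A)$ let $N(s)$ be the least norm of an effective divisor on $Y$ representing the class of $s$ in $\Cl$.

The following statements were formulated in \cite{MV} for two factors over number fields.

\begin{conj*}[Michel--Venkatesh]
For $f\in C_c^\infty([\bG])$ we have $\int_{[\bT]}(f-f^+)(\iota(t){\rm g})\,dt\to0$ in each of the following situations.
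\begin{enumerate}
\item[(a)] The $B_j$ are pairwise non-isomorphic and $D\to\infty$.
\item[(b)] The triples $(B_j,\sO_j,\iota_j)$ coincide, ${\rm g}_j=\iota_j(s_j){\rm g}_0$ with $s_j\in\bT(\A)$, and $N(s_i/s_j)\to\infty$ for all $i\ne j$.
\end{enumerate}
\end{conj*}

\subsection{Main results}
For each $k\ge 2$ there are positive constants $q_0,\delta,A$, depending only on $k$, such that the following three theorems hold for all odd $q\ge q_0$.

\begin{theorem}\label{thm1}
Let $B_1,\dots,B_k$ be pairwise non-isomorphic and let $f\in C_c^\infty([\bG])$. For every $E$ and every $(\iota,{\rm g})$ satisfying \eqref{optimal} we have
\[
\int_{[\bT]}f(\iota(t){\rm g})\,dt=\int_{[\bT]}f^+(\iota(t){\rm g})\,dt+O_f(D^{-\delta}).
\]
\end{theorem}

\begin{theorem}\label{thm2}
Suppose instead that the triples $(B_j,\sO_j,\iota_j)$ coincide and that ${\rm g}_j=\iota_j(s_j){\rm g}_0$ with $s_j\in\bT(\A)$. Then the same formula holds with the error term $O_f\big(\max_{i\ne j}N(s_i/s_j)^{-\delta}\big)$.
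\end{theorem}

Both are consequences of a bound that is uniform in all the data. To state it we conjugate $\sO_j$ by ${\rm g}_j$. Thus, from now on, ${\rm g}=1$ and each $\sO_j$ is a maximal order containing $\cO_Y$. We suppress $\iota_j$ and $\pi_*$ from the notation.

The distance between two maximal orders of one algebra is $\dist(\sO,\sO')=\dim_{\F_q}\sO/(\sO\cap\sO')$. Put
\begin{equation}\label{defd}
d_{ij}=\inf_\alpha\dist(\sO_i,\alpha^{-1}\sO_j),\qquad d=\min\big(m,\min_{i\ne j}d_{ij}\big),
\end{equation}
where $\alpha$ runs over the isomorphisms $B_i\to B_j$ that are the identity on $E$. Thus $d_{ij}=\infty$ if $B_i\not\simeq B_j$.

For an effective divisor $\nf$ on $X$, let $K_{\sO}(\nf)$ be the principal congruence subgroup of level $\nf$ in $\widehat\sO^\times$. The \emph{height} of $x\in[\bG_j]$ is the largest Harder--Narasimhan slope of the order $x\sO_jx^{-1}$, viewed as a vector bundle on $X$. It is bounded on compact sets. We say that a tuple $f=(f_j)$ of functions on the $[\bG_j]$ has \emph{complexity at most $\lambda$}, where $\lambda\ge1$, if
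\begin{itemize}
\item $|f_j|\le1$, and $f_j$ is supported on points of height at most $\lambda$;
\item each $f_j$ is right invariant under $K_{\sO_j}(\nf)$, for some $\nf$ with $\deg\nf\le\lambda$;
\item $g_X$ and the degrees of the discriminants of the $B_j$ are at most $\lambda$.
\end{itemize}
For a character $\chi$ of $[\bT]$ put
\[
\cE(f,\chi)=\int_{[\bT]}\Big(\prod_jf_j(t)-\prod_jf_j^+(t)\Big)\chi(t)\,dt .
\]

\begin{theorem}\label{thm3}
If $f$ has complexity at most $\lambda$, then $|\cE(f,\chi)|\le q^{A\lambda-\delta d}$ for every $\chi$.
\end{theorem}

Summing over $\chi$ extends Theorem \ref{thm1} to subgroups of $[\bT]$ whose index is at most a small power of $D$. The uniformity in $\lambda$ also gives a bound of Linnik type. For pairwise non-isomorphic division algebras, the packet meets every tuple of ideal classes allowed by the reduced norm as soon as $D$ exceeds a fixed power of $q^{g_X}$ times the norms of their discriminants. This is the analogue of the surjectivity of simultaneous supersingular reduction \cite{ALMW}, with a polynomial threshold.

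\begin{remark}
We prove nothing over number fields or for small $q$. As in \cite{BB,ST}, we only consider packets attached to the maximal order of $E$. We have not optimized $\delta$ or $q_0$.
\end{remark}

\subsection{Beyond the Riemann Hypothesis}
The method of \cite{BB} expands the joint period in class group characters and then takes absolute values. The model in \cite[\S5]{BB} predicts that only a power of $\log D$ can be saved after this step. So the truth of the Riemann Hypothesis over $F$ does not suffice for Theorem \ref{thm1}.

We use the same expansion, but we show that few characters are needed. Consider
\[
\cP(s)=\int f_1(ts_1)\cdots f_k(ts_k)\,dt
\]
as a function of the shifts $s_j$, which we let vary in the Prym variety $P$ of $Y/X$. Waldspurger's formula makes every non-trivial Fourier coefficient of $\cP$ small. We prove that outside a tiny set of shifts, which does not contain the one we care about, $\cP$ is within a small power of $D^{-1}$ of a sum of only $C^m$ characters. For large $q$ this number is a small power of $D$, and the theorem follows.

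The approximation comes from geometry. The function $\cP(s)$ counts points on a variety $Z_s$. If the map from $P$ to the product of the $k$ moduli stacks has a small critical locus, then the upper cohomology of $Z_s$ is locally constant in $s$. The trace function of a local system on an abelian variety is a sum of characters, and we never need to identify this local system.

The main step is the bound for the critical locus in Proposition \ref{crit}, which takes the place of measure rigidity. A large critical locus forces the torus into a proper Lie subalgebra of small height, and Goursat's lemma then links two of the factors.

The general strategy of combining a stable range of cohomology with exponential Betti bounds is that of \cite{ST}. Controlling vanishing cycles by the dimension of a singular locus goes back to Deligne and Katz (see the appendix to \cite{Ho}), and has been used extensively over function fields by Sawin \cite{Sa2}. Our Betti bound rests on a theorem of Wan and Zhang \cite{WZ}. Small shifts are treated through Hecke correspondences, as in \cite{EMV}.

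\subsection{The plan of the paper}
Section \ref{sec2} sets up the geometric dictionary and deduces Theorems \ref{thm1} and \ref{thm2} from Theorem \ref{thm3}. Section \ref{sec3} reduces the latter to a more special statement, Theorem \ref{thm4}. The critical locus is bounded in Section \ref{sec4} and the Betti numbers in Section \ref{sec5}. Theorem \ref{thm4} is proved in Section \ref{sec6}. The appendix contains the bound for twisted periods on one factor.

All implied constants, and the constant $C$, which may change from line to line, depend only on $k$. Factors of size $C^\lambda$ are absorbed into $q^{O(\lambda)}$. We write $\kappa=\overline\F_q$.

\section{Converting from adelic to geometric language}\label{sec2}

\subsection{Slopes}\label{slopes}
Let $\cV$ be a vector bundle of bounded rank on a curve of genus $g$ over $\kappa$, with extremal Harder--Narasimhan slopes $\mu_{\min}\le\mu_{\max}$. By Serre duality, $H^1(\cV)=0$ if $\mu_{\min}>2g-2$, and $\cV$ is globally generated if $\mu_{\min}\ge2g$.

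Applying this to a twist of the dual, we see that $\cV$ embeds in $M^{\oplus{\rm rk}\,\cV}$ for every line bundle $M$ of degree at least $\mu_{\max}+2g$. Hence $h^0(\cV)\ll|\mu_{\max}|+g+1$. Moreover $\mu_{\max}(\cV\otimes\cV')\le\mu_{\max}(\cV)+\mu_{\max}(\cV')+O(g+1)$, and dually for $\mu_{\min}$.

\subsection{Viewing $[\bT]$ geometrically}\label{prym}
We have $\pi_*\cO_Y=\cO_X\oplus\cL^{-1}$ with $\deg\cL=m$, and $Y$ has genus $m+2g_X-1$. Since $\pi$ is ramified, $\pi^*$ is injective and $P=\ker(\Nm:\Pic_Y\to\Pic_X)$ is an abelian variety. Its tangent space is $H^1(X,\cL^{-1})$, and its dimension is $n=m+g_X-1$. By Weil's bound,
\begin{equation}\label{weil}
|P(\F_q)|\ge(\sqrt q-1)^{2n}\ge 6^{-n}q^n .
\end{equation}
The group $[\bT]/\widehat\cO_E^\times=\Cl$ has order $2|P(\F_q)|$. The kernel of $P(\F_q)\to\Cl$ is $\pi^*\Pic(X)[2]$, of order at most $4^{g_X}$. So the image has index at most $2\cdot4^{g_X}$.

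\subsection{Viewing $[\bG]$ geometrically}
Let $\sA$ be an order of a quaternion algebra $B$. Its degree as a vector bundle is minus the degree of its reduced discriminant. The double coset of $x$ in $B^\times\backslash B^\times(\A)/\widehat\sA^\times$ corresponds to the isomorphism class of the right $\sA$-module $x\sA$. This module is locally free of rank one, and its endomorphism sheaf is $x\sA x^{-1}$. If $\cO_Y\subset\sA$ and $x\in\A_E^\times$ represents $L$, the module is $L\otimes_{\cO_Y}\sA$, and its reduced norm is the line bundle $\Nm L$.

By the mass formula, $K_{\sO_j}(\nf)$ has volume at least $q^{-O(\lambda)}$. The stabilizer of a point of height at most $h$ has order at most $4^{g_X}|H^0(x\sO_jx^{-1})|\le q^{O(\lambda+h)}$. Each such point of $[\bG_j]/K_{\sO_j}(\nf)$ therefore has mass at least $q^{-O(\lambda+h)}$, and
\begin{equation}\label{count}
|\{x\in[\bG_j]/K_{\sO_j}(\nf)\text{ of height at most }h\}|\le q^{O(\lambda+h)} .
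\end{equation}

\subsection{Viewing the distances geometrically}\label{trees}
At a place $v$ where $B$ splits, the local maximal orders are the vertices of a tree. The function $\dist$ is the sum of the local distances, weighted by $\deg v$. The vertices containing $\cO_{E,v}$ form a line, an edge or a point, according as $v$ is split, ramified or inert in $E$. In these three cases, conjugation by $y\in E_v^\times$ moves such a vertex by $|\ord_\pf y-\ord_{\bar\pf}y|$, by the parity of $\ord y$, or not at all.

The weighted sum of these numbers over all $v$ is the least degree of an effective divisor congruent to ${\rm div}(y)$ modulo $\pi^*\Div(X)$. The places where $B$ ramifies contribute at most $\lambda$ to it. In the setting of Theorem \ref{thm2}, each $\alpha$ in \eqref{defd} is conjugation by an element of $E^\times$. Hence $q^{d_{ij}}\ge q^{-\lambda}N(s_i/s_j)$. Also $N(s)\le q^{m+2g_X}$ by Riemann--Roch.

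Finally, any $f\in C_c^\infty([\bG])$ is a finite sum of pure tensors, and replacing $(\sO_j,f_j)$ by $({\rm g}_j\sO_j{\rm g}_j^{-1},f_j(\cdot\,{\rm g}_j))$ preserves the complexity. So Theorem \ref{thm3} implies Theorems \ref{thm1} and \ref{thm2}, after decreasing $\delta$.

\section{Reduction to invariant test functions}\label{sec3}

The core of the paper is the following statement, valid for all $k\ge1$ and all odd $q$.

\begin{theorem}\label{thm4}
There are $A,\delta>0$, depending only on $k$, with the following property. If $f$ has complexity at most $\lambda$ and each $f_j$ is right invariant under $\widehat\cO_E^\times$, then
\[
|\cE(f,1)|\le C^mq^{A\lambda-\delta d}.
\]
\end{theorem}

In this section we deduce Theorem \ref{thm3} from it. We must remove the invariance assumption and the factor $C^m$. We assume $q\geq256$.

\subsection{Multiple mixing on one factor}

\begin{lemma}\label{mixing}
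Let $\sO_1,\dots,\sO_r$, with $r\le k$, be maximal orders of one algebra $B$, all containing $\cO_Y$, whose mutual distances are at least $d$. Let $f_j$ be bounded by $1$ and invariant under $K_{\sO_j}(\nf)$. Suppose that $g_X$, $\deg\nf$ and the degree of the discriminant of $B$ are at most $\lambda$. Then
\[
\|(f_1\cdots f_r)^+-f_1^+\cdots f_r^+\|_\infty\le q^{O(\lambda)-d/2^{r+2}}.
\]
\end{lemma}

\begin{proof}
We start with a local bound. Let $\pf_v$ be the maximal ideal of $\cO_v$ and let $w\ge1$. Let $\Pi_+$ and $\Pi_-$ denote averaging over the upper unipotent matrices with entry in $\cO_v$ and over the lower ones with entry in $\pf_v^{-w}$. We claim that in any tempered representation of $\PGL_2(F_v)$,
\begin{equation}\label{herz}
\|\Pi_+\Pi_-\|\le(w+3)q_v^{-w/2}\le q_v^{-w/4}.
\end{equation}
By Herz's majorization principle \cite{He} it suffices to treat the unitary induction of the trivial character of the Borel subgroup. Realize it on $L^2(F_v)$, so that $\Pi_+$ averages over cosets of $\cO_v$. The image of $\Pi_-$ consists of the functions $|x|^{-1}h(1/x)$ with $h$ invariant under $\pf_v^{-w}$. It is thus spanned by functions supported in $|x|<q_v^{-w}$, on which $\Pi_+$ has norm at most $q_v^{-w/2}$, and the unit vector $e=q_v^{-w/2}|x|^{-1}\mathbf 1_{|x|\ge q_v^{-w}}$. Since $\|\Pi_+e\|\le(w+2)q_v^{-w/2}$, the claim follows.

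At each place where $B$ splits, the vertices $\sO_{j,v}$ lie on a line by \S\ref{trees}, at positions $x_{j,v}\in\Z$, say. For a partition of $\{1,\dots,r\}$ into non-empty sets $I,J$ put
\[
w_v=\max\big(0,\ \min_{j\in J}x_{j,v}-\max_{i\in I}x_{i,v}\big).
\]
The sum of $w_v$ over all $(I,J)$ is the diameter of $\{x_{j,v}\}_j$. We can therefore choose $(I,J)$ with $\sum_vw_v\deg v\ge d/2^r$.

Put $\Phi_I=\prod_{i\in I}f_i$, define $\Phi_J$ likewise, and let $n_v=\ord_v\nf$. In suitable coordinates, $\Phi_I$ is invariant under the upper unipotent matrices with entry in $\pf_v^{n_v}$, and $\Phi_J$ under the lower ones with entry in $\pf_v^{n_v-w_v}$. Writing $\eta$ for $\eta\circ\Nrd$, we have
\[
(\Phi_I\Phi_J)^+-\Phi_I^+\Phi_J^+=\sum_\eta\big\langle\Phi_I-\Phi_I^+,\ \eta\,\overline{(\Phi_J-\Phi_J^+)}\big\rangle\,\eta .
\]
Away from $\nf$ and the discriminant, all $f_j$ are invariant under the diagonal units that fix the line. So only characters $\eta$ unramified at these places contribute, and there are $q^{O(\lambda)}$ of them.

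By Drinfeld's theorem \cite{Dr} and the Jacquet--Langlands correspondence, the orthogonal complement of the characters is a direct integral of tensor products of tempered representations. Hence \eqref{herz}, applied with $w=w_v-2n_v$ wherever this is positive, bounds each inner product by $q^{\lambda/2-d/2^{r+2}}$. The lemma follows by induction on $r$.
\end{proof}

\subsection{Removing the invariance}
We average over prime ideals, as in Venkatesh's treatment of twisted periods \cite{Ve}.

\begin{lemma}\label{vdc}
After changing the constants, the bound of Theorem \ref{thm4} holds for $\cE(f,\chi)$, for all $\chi$ and all $f$ of complexity at most $\lambda$.
\end{lemma}

\begin{proof}
The group $\widehat\cO_E^\times$ acts on functions of level $\nf$ through a quotient of order at most $q^{2\lambda}$. At the cost of a factor $q^{O(\lambda)}$, we may assume that each $f_j$, and with it $f_j^+$, transforms by a character of this group.

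Fix a small $\varepsilon>0$. We may assume that $d/\lambda$ is large and that $q^{\varepsilon d/2}\ge C^m$, since otherwise the claim is trivial. Choose an odd integer $a\in[\varepsilon d,2\varepsilon d]$, and let $\mathscr S$ be the set of places of $E$ of degree $a$ that are unramified over $F$. They are split over $F$, and $|\mathscr S|\ge q^{a/2}$ by Weil's bound. Let $\varpi_\pf$ be a uniformizer at $\pf$, and put $\Psi=\prod f_j-\prod f_j^+$. Translation invariance and Cauchy--Schwarz give
\[
|\cE(f,\chi)|^2\le\frac4{|\mathscr S|}+\max_{\pf\ne\qf\in\mathscr S}\Big|\int_{[\bT]}\Psi(t\varpi_\pf)\overline{\Psi(t\varpi_\qf)}\,dt\Big| .
\]
The integral is an alternating sum of four terms $\int\prod_jh_j$, where $h_j(x)=u_j(x\varpi_\pf)\overline{u'_j(x\varpi_\qf)}$ and $u,u'\in\{f,f^+\}$. Each $h_j$ is invariant under $\widehat\cO_E^\times$.

If $u=u'=f^+$, then $h_j=h_j^+$. Otherwise $(h_j)$ has complexity at most $\lambda+2a$, and Theorem \ref{thm4} lets us replace the $h_j$ by the $h_j^+$. The orders $\varpi_\pf\sO_j\varpi_\pf^{-1}$ and $\varpi_\qf\sO_j\varpi_\qf^{-1}$ are at distance $2a$. Lemma \ref{mixing} therefore replaces $h_j^+(x)$ by $f_j^+(x\varpi_\pf)\overline{f_j^+(x\varpi_\qf)}$ in all four terms, which then cancel. We obtain
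\[
|\cE(f,\chi)|^2\le q^{O(\lambda)}\big(q^{-a/8}+C^mq^{2Aa-\delta d}\big),
\]
which suffices if $\varepsilon\le\delta/8A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $A,\delta$ be admissible in Lemma \ref{vdc} for any number of factors up to $k$, and put $\varepsilon=\min(1/2,\delta/2Ak)$. We use a gap argument of the kind familiar from multiple mixing \cite{BEG}. By the pigeonhole principle there is $\theta\in[\varepsilon^{k^2}m,m]$ such that no $d_{ij}$ lies in $(\varepsilon\theta,\theta]$. By the triangle inequality, $d_{ij}\le\varepsilon\theta$ is an equivalence relation.

Choose a representative $c$ in each class. For $j$ in that class, identify $B_j$ with $B_c$ by an isomorphism attaining $d_{cj}$. The product $\Phi_c=\prod_{j\sim c}f_j$ is then a function on $[\bG_c]$, and the tuple $(\Phi_c)$ has complexity at most $\lambda+k\varepsilon\theta$ relative to the orders $\sO_c$. The representatives are more than $\theta$ apart, so Lemma \ref{vdc} gives
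\[
|\cE((\Phi_c),\chi)|\le C^mq^{A\lambda-\delta\theta/2}\le q^{A\lambda-\delta\theta/4}
\]
for $q\ge q_0(k)$. Lemma \ref{mixing} gives $\Phi_c^+=\prod_{j\sim c}f_j^++O(q^{O(\lambda)-d/2^{k+2}})$. Since $\theta\ge\varepsilon^{k^2}d$, the theorem follows. \qed

\section{The critical locus}\label{sec4}

\subsection{Setting up}\label{setup}
From now on $f$ is as in Theorem \ref{thm4}. Then $f_j$ is invariant under the units of the order
\[
\sA_j=\cO_Y+\sO_j(-\nf),\qquad -3\lambda\le\deg\sA_j\le0 .
\]
Fix $L_0\in\Pic(Y)$ and a Poincar\'e bundle $(L_t)_{t\in P}$ over $\F_q$. We write $P$ additively. Put
\[
\cM_j(t)=L_0\otimes L_t\otimes_{\cO_Y}\sA_j,\qquad \sA_j(t)=\mathcal End_{\sA_j}\cM_j(t)=\cO_X\oplus\gf_j(t),
\]
where $\gf_j(t)$ is the trace zero part. In this section we work over $\kappa$ unless rationality is mentioned, and we keep the letters $F,E,B_j$ for the base changes. Note that $E$ remains a field. The order $\sA_j(t)$ is a conjugate of $\sA_j$ by an idele of $E$, so $\deg\gf_j(t)=\deg\sA_j$.

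Write $E=F(\varphi)$ with $\varphi^2\in F$. The trace zero part of $B_j$ is $\tf\oplus\tf^\perp$, where $\tf=F\varphi$. Here $\tf^\perp$ is a line over $E$, on which $\ad\varphi$ acts by $2\varphi$ and $\Ad u$ by $u/\bar u$. So $\tf$ and $\tf^\perp$ are the only proper non-zero subspaces stable under $\ad\varphi$.

Since $\cO_Y$ is a maximal order, $\tf\cap\gf_j(t)=\cL^{-1}$. The Lie bracket is a non-zero map $\bigwedge^2(\tf^\perp\cap\gf_j(t))\to\cL^{-1}$. Hence
\begin{equation}\label{stable}
\deg\cV\le-m\quad\text{if $\cV\subset\gf_j(t)$ has rank $1$ or $2$ and is stable under $\ad\varphi$.}
\end{equation}
Stability always refers to the generic fibre.

For $t\in P$ and $s=(s_1,\dots,s_k)\in P^k$ put
\[
\gf(t,s)=\bigoplus_j\gf_j(t+s_j),\qquad \cQ(t,s)=\gf(t,s)/\cL^{-1},
\]
with $\cL^{-1}$ embedded diagonally. The \emph{critical locus} is the closed set
\[
\Crit=\{(t,s): H^1(X,\cQ(t,s))\ne0\}\subset P\times P^k .
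\]
It is the set where $H^1(\cL^{-1})\to H^1(\gf(t,s))$ is not surjective. We write $\Crit_s\subset P$ for its fibres.

\subsection{Geometric distances}
For $i\ne j$ let $e_{ij}(s)$ be the minimum of
\[
e(\alpha)=-\deg\big(\gf_i(s_i)\cap\alpha^{-1}\gf_j(s_j)\big)
\]
over all isomorphisms $\alpha:B_i\to B_j$ over $\kappa(X)$ that are the identity on $E$. Such an $\alpha$ commutes with conjugation by ideles of $E$. So $e_{ij}(s)$ does not depend on $L_0$, and it is unchanged if the same $t$ is added to $s_i$ and $s_j$.

\begin{lemma}\label{unique}
If $\alpha\ne\alpha'$, then $e(\alpha)+e(\alpha')\ge2m$. Consequently, if $s$ is defined over $\F_Q$ and $e(\alpha)<m$, then $\alpha$ is defined over $\F_Q(X)$. In particular $e_{ij}(0)\ge d$.
\end{lemma}

\begin{proof}
The sheaf $\gf'=\gf_i\cap\alpha^{-1}\gf_j\cap\alpha'^{-1}\gf_j$ has degree at least $-e(\alpha)-e(\alpha')$, because $\deg\gf_i\le0$. By Skolem--Noether, $\alpha'=\Ad u\circ\alpha$ with $u\in E\setminus F$. So the map $\alpha-\alpha':\gf'\to\gf_j$ has kernel $\cL^{-1}$, and its image has generic fibre $\tf^\perp$. Then \eqref{stable} gives $\deg\gf'\le-2m$.

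The second claim follows by Galois descent. For the third, suppose $e_{ij}(0)<m$. The minimizing $\alpha$ is then defined over $\F_q(X)$, and $e(\alpha)\ge-\deg(\sO_i\cap\alpha^{-1}\sO_j)\ge d_{ij}$.
\end{proof}

\begin{lemma}\label{bad}
Let $b<m$ and let $Q$ be a power of $q$. The number of $s\in P^k(\F_Q)$ with $e_{ij}(s)\le b$ for some $i\ne j$ is at most $C^mQ^{O(b+\lambda)}|P(\F_Q)|^{k-1}$.
\end{lemma}

\begin{proof}
We work over $\F_Q$. Fix $i,j$ and all coordinates but $s_j$. Let $w,w'$ be two admissible values of $s_j$, and represent $L_0\otimes L_w$ and $L_0\otimes L_{w'}$ by ideles $z,z'$. By Lemma \ref{unique} the two minimizing isomorphisms are rational, say $\alpha$ and $\Ad u\circ\alpha$.

Both $\Ad(z)\sA_j$ and $\Ad(u^{-1}z')\sA_j$ meet $\alpha\sA_i(s_i)$ in a sheaf of degree at least $-b$. So their intersection has colength at most $2b$ in each of them. Put $y=u^{-1}z'/z$. Since $\Ad y$ acts on $\tf^\perp$ by $y/\bar y$, restricting to $\tf^\perp$ gives
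\[
\sum_{v=\pf\bar\pf\ \text{split}}|\ord_\pf y-\ord_{\bar\pf}y|\deg v\le2b .
\]
Modulo $\pi^*\Div(X)$, the divisor of $y$ is determined by these differences and by its parities at the at most $2m$ ramified places. There are $Q^{O(b+\lambda)}$ effective divisors of degree at most $2b$ on $X$. This leaves at most $2^{2m+2b}Q^{O(b+\lambda)}$ possibilities for the class of $y$ modulo $\pi^*\Pic(X)$. That class is the image of $w'-w$, and it determines $w'-w$ up to $4^{g_X}$ choices by \S\ref{prym}.
\end{proof}

\subsection{Gaps between slopes}
The next lemma is a variant of the tangent space computation in Brill--Noether theory.

\begin{lemma}\label{gap}
Let $s\in P^k(\kappa)$, and let $\Sigma\subset P$ be an irreducible closed subvariety of codimension $\rho$. There is $t\in\Sigma(\kappa)$ with the following property. If $\cV$ is one of the bundles $\gf_j(t+s_j)$ or $\cQ(t,s)$, then every subbundle $\cV'\subset\cV$ with
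\begin{equation}\label{largegap}
\mu_{\min}(\cV')-\mu_{\max}(\cV/\cV')\ge\rho+4g_X+4
\end{equation}
is stable under $\ad\varphi$.
\end{lemma}

\begin{proof}
Fix $x_0\in X(\kappa)$. As $t$ varies, the bundles $\cV$ form a bounded family. So $h^0(\cV(-ax_0))$ is a non-constant function of $t$ for only finitely many $a\in\Z$. Choose a smooth point $t$ of $\Sigma$ near which all these functions are constant on $\Sigma$.

Put $a=\lfloor\mu_{\min}(\cV')\rfloor-2g_X$ and $b=\lceil\mu_{\max}(\cV/\cV')\rceil+2g_X$. Then $a-b\ge\rho+2$, and both $\cV'(-ax_0)$ and $(\cV/\cV')^\vee(bx_0)$ are globally generated. If $\cV'$ is not stable, these two bundles have sections $v$ and $\theta$ such that
\[
\xi=\langle\theta,\ad(\cdot)v\rangle\in H^0\big(\cL((b-a)x_0)\big)
\]
is non-zero.

A tangent vector $u\in H^1(\cL^{-1})$ deforms $\cV$ by the class $\ad(u)\in H^1(\mathcal End\,\cV)$. By Grauert's theorem, $v$ extends along $\Sigma$. So $\ad(u)v=0$ in $H^1(\cV(-ax_0))$ for every $u\in T_t\Sigma$. Pair this with $\theta\omega$, where $\omega\in H^0(\Omega_X((a-b)x_0))$. We find that $\xi\omega\in H^0(\cL\otimes\Omega_X)=T_t^*P$ annihilates $T_t\Sigma$. These covectors span a space of dimension at least $a-b-1>\rho$, a contradiction.
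\end{proof}

\subsection{Bounding the critical locus}

\begin{prop}\label{crit}
Let $s\in P^k(\kappa)$. If $\Crit_s$ has a component of codimension $\rho$ in $P$, then
\[
\min\big(m,\min_{i\ne j}e_{ij}(s)\big)\ll\rho+\lambda .
\]
\end{prop}

\begin{proof}
Put $\tau=\rho+\lambda$. We may assume that $m/\tau$ is larger than any given constant. Choose $t$ on the component as in Lemma \ref{gap}, and write $\gf_j,\gf,\cQ$ for the bundles at $(t,s)$.

Call a bundle \emph{balanced} if all its slopes are $O(\tau)$. By \S\ref{slopes}, sums, duals and tensor products of balanced bundles are balanced. The image of a map between balanced bundles is balanced, being a quotient of one and a subsheaf of the other. If a subbundle of a balanced bundle has degree at least $-O(\tau)$, then it and its quotient are balanced. In particular this applies to the kernel of such a map.

\emph{Step 1: $\gf$ is balanced.} A proper step in the Harder--Narasimhan filtration of $\gf_j$ has slope at least $\frac13\deg\gf_j\ge-\lambda$. By \eqref{stable} it is not stable under $\ad\varphi$, so it does not satisfy \eqref{largegap}. Thus consecutive slopes of $\gf_j$ differ by $O(\tau)$.

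\emph{Step 2: a stable subspace.} Since $H^1(\cQ)\ne0$, we have $\mu_{\min}(\cQ)\le2g_X-2$. On the other hand $\deg\cQ\ge m-3k\lambda$. So some step of the filtration of $\cQ$ satisfies \eqref{largegap}. Let $\cQ'$ be the largest such step. All slopes of $\cQ/\cQ'$ are then at most $O(\tau)$.

The preimage $\cW$ of $\cQ'$ is a proper subbundle of $\gf$ of degree at least $-O(\tau)$. Hence $\cW$ and $\gf/\cW$ are balanced. The generic fibre of $\cW$ contains the diagonal element $\varphi$, and it is stable under $\ad\varphi$ by Lemma \ref{gap}.

\emph{Step 3: a subalgebra.} Let $\hf$ be the kernel of the map $\gf\to\mathcal Hom(\cW,\gf/\cW)$ given by the bracket. It is balanced. Its generic fibre is the normalizer of that of $\cW$, a Lie algebra containing $\varphi$. The generic fibres of the $\gf_j$ are simple, since $q$ is odd, and $\varphi$ has a non-zero component in each. So no proper ideal contains $\varphi$, and $\hf\ne\gf$.

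\emph{Step 4: linking two factors.} The image of $\hf$ in $\gf_j$ is balanced, non-zero and stable under $\ad\varphi$. By \eqref{stable} it has rank $3$. We now use Ribet's argument \cite{Ri} on the generic fibres. Suppose that $\hf$ surjects onto every $\gf_i\oplus\gf_j$. Then for each $j\ne i$ the kernel of $\hf\to\gf_j$ surjects onto $\gf_i$. Iterated brackets of these kernels give $\gf_i\subset\hf$ for all $i$, contrary to Step 3.

By Goursat's lemma, the image of $\hf$ in some $\gf_i\oplus\gf_j$ is therefore generically the graph of a Lie algebra isomorphism $\alpha$, and $\alpha(\varphi)=\varphi$. For $x,y$ of trace zero we have $2xy=[x,y]+{\rm Trd}(xy)$, and $4\,{\rm Trd}(xy)$ is the Killing form. So $\alpha$ extends to an isomorphism $B_i\to B_j$ that is the identity on $E$. The image of $\hf$ is balanced and is a subsheaf of full rank of $\gf_i\cap\alpha^{-1}\gf_j$. Hence $e_{ij}(s)\ll\tau$.
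\end{proof}

\section{A bound on Betti numbers}\label{sec5}

For each $j$ let $V_j=x_j\sA_j$, where $x_j$ has height at most $\lambda$ and $\Nrd V_j\simeq\Nm L_0$. Let $Z\to P\times P^k$ be the $\F_q$-scheme of tuples $(t,s,\gamma_1,\dots,\gamma_k)$, where
\[
\gamma_j:V_j\xrightarrow{\ \sim\ }\cM_j(t+s_j)
\]
is an isomorphism taken up to scalars. Its non-empty fibres over $P\times P^k$ are torsors under $\prod_j{\rm Aut}(V_j)/\mathbb G_m$, which has dimension $O(\lambda)$. Let $Z_s$ be the fibre over $s\in P^k$.

We use the following theorem of Wan and Zhang \cite[\S1.1]{WZ}. \emph{If a closed subvariety of affine $N$-space over an algebraically closed field is defined by any number of polynomials of degree at most $r$, then the sum of its compactly supported $\ell$-adic Betti numbers is at most $3(24r+12)^N$.}

\begin{prop}\label{betti}
If $\lambda\le m$, then $\sum_i\dim H^i_c(Z_s,\Ql)\le C^m$ for all $s\in P^k(\kappa)$.
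\end{prop}

\begin{proof}
We construct a finite \'etale cover of $Z_s$ cut out by quadrics in $O(m)$ variables. We may assume that $Z_s$ is non-empty and, after translating $t$, that $V_j=\cM_j(s_j)$.

Left multiplication makes $\cW_j=\mathcal End(V_j)$ a rank two bundle on $Y$, and ${\rm Hom}(V_j,L\otimes V_j)=H^0(Y,L\otimes\cW_j)$. For $\gamma_j$ in this space, $\Nrd\gamma_j$ is a section of $\Nm L$. It vanishes nowhere exactly when $\gamma_j$ is an isomorphism.

Put $\cW=\bigoplus\cW_j$, and let $\sigma$ be the involution of $Y/X$. A bundle of slope $\mu$ on $Y$ has slope $(\mu-m)/2$ on $X$, so $\mu_{\max}(\cW)\le m+2\lambda$ on $Y$. Since $Y$ has genus at most $3m$, \S\ref{slopes} shows that
\[
H=H^0(Y,\cW\otimes\sigma^*\cW)
\]
has dimension $O(m)$. We view its elements as $2k\times2k$ matrices over $E$.

The reduced norm is a Hermitian form on the $E$-vector space $B_j$. So there is an $E$-linear form $b_j$ on the generic fibre of $\cW_j\otimes\sigma^*\cW_j$ with $b_j(x\otimes\sigma x)=\Nrd x$. Choose $y_0\in Y(\kappa)$ at which all $b_j$ are regular. For $h\in H$ let $\nu_j(h)$ be the value at $y_0$ of $b_j$ applied to the $j$th diagonal block of $h$. Define
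\[
\mathcal X=\{h\in H:\ h\text{ is Hermitian},\ \textstyle\bigwedge^2h=0,\ \nu_1(h)=\dots=\nu_k(h)=1\}.
\]
These equations are linear or quadratic over $\kappa$. So the Betti numbers of $\mathcal X$ sum to at most $C^m$.

Let $h\in\mathcal X$. It has rank one, so its columns span a line subbundle $L^{-1}\subset\cW$. Write $\gamma=(\gamma_j)\in H^0(L\otimes\cW)$ for the inclusion. Since $h$ is Hermitian,
\begin{equation}\label{herm}
h=e\cdot\gamma\otimes\sigma^*\gamma\qquad\text{with }e\in H^0(X,\Nm L^{-1}).
\end{equation}
The function $e\Nrd\gamma_j$ is regular on $X$, so it is the constant $\nu_j(h)=1$. Hence $\Nm L$ is trivial, each $\gamma_j$ is an isomorphism, and $h$ vanishes nowhere. The last property shows that the image of $h$ is a line subbundle also in families. We obtain a morphism $\mathcal X\to Z_s$.

Conversely, take a point of $Z_s$ and a trivialization $e$ of $\Nm L^{-1}$. The conditions $e\Nrd\gamma_j=1$ determine each $\gamma_j$ up to sign, and \eqref{herm} then defines a point of $\mathcal X$. Rescaling $e$ gives the same set of tensors. Thus $\mathcal X\to Z_s$ is a torsor under $\{\pm1\}^k/\{\pm1\}$, and $H_c^*(Z_s,\Ql)$ is a direct summand of $H_c^*(\mathcal X,\Ql)$.
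\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{sec6}

\subsection{Setting up the proof}\label{start}
For $s\in P^k(\F_q)$ put
\[
\cP(s)=\frac1{|P(\F_q)|}\sum_{t\in P(\F_q)}\prod_jf_j\big(\cM_j(t+s_j)\big),
\]
and define $\cP^+$ in the same way using the $f_j^+$. Then $\cE(f,1)$ is the average of $\cP(0)-\cP^+(0)$ over the classes $L_0\in\Cl$. It suffices to bound this difference.

Put $\rho=\lfloor\varepsilon d\rfloor$, with $\varepsilon>0$ small in terms of $k$. We may assume $\lambda\le\rho$, since otherwise the theorem is trivial. We write $M$ for any quantity of size $C^mq^{O(\lambda)}$. Let
\[
U=\{s\in P^k:\dim\Crit_s\le n-\rho\}.
\]
This set is open and defined over $\F_q$, because $\Crit$ is proper over $P^k$.

By Proposition \ref{crit}, each $s\in P^k(\kappa)$ outside $U$ satisfies $e_{ij}(s)\le b$ for some $i\neq j$, where $b=O(\rho)$. For small $\varepsilon$ we have $b<d\le m$, so Lemma \ref{unique} gives $0\in U$. Next apply Lemma \ref{bad}, with \eqref{weil} for $Q=q$ and with the Lang--Weil estimate for $Q\to\infty$. For small $\varepsilon$ we obtain
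\begin{equation}\label{Ubig}
\frac{|(P^k\setminus U)(\F_q)|}{|P^k(\F_q)|}\le C^mq^{-m/2},\qquad {\rm codim}(P^k\setminus U)\ge2 .
\end{equation}

\subsection{The upper cohomology}
Let $Z$ be as in Section \ref{sec5}. Let $c=O(\lambda)$ be twice the dimension of the non-empty fibres of $Z\to P\times P^k$. Let $\mathcal R^i$ be the $i$th direct image with compact supports of $\Ql$ under $Z\to P^k$. Its stalks are the groups $H^i_c(Z_s,\Ql)$, which vanish for $i>2n+c$.

\begin{lemma}\label{lisse}
The sheaf $\mathcal R^i$ is lisse on $U$ for $i>2n-\rho+c+1$.
\end{lemma}

\begin{proof}
Let $\cK$ be the direct image with compact supports of $\Ql$ under $Z\to P\times P^k$. Its cohomology sheaves lie in degrees at most $c$.

Let $\mathfrak B_j$ be the stack of locally free right $\sA_j$-modules of rank one whose reduced norm has the class of $\Nm L_0$, and put $\mathfrak B=\prod\mathfrak B_j$. The stack of all such modules, without the norm condition, is smooth. Its map to the Picard scheme of $X$ is smooth as well, because the trace is split surjective. So $\mathfrak B$ is smooth, and its tangent space at $(\cM_j(t+s_j))_j$ is $H^1(\gf(t,s))$. The morphism
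\[
P\times P^k\to\mathfrak B\times P^k,\qquad (t,s)\mapsto\big((\cM_j(t+s_j))_j,\,s\big),
\]
is therefore smooth outside $\Crit$.

The scheme $Z$ is the pullback of the representable morphism $(B\mathbb G_m)^k\to\mathfrak B$ given by the $V_j$ and their scalar automorphisms. So $\cK$ is pulled back from $\mathfrak B$. Every constructible complex is universally locally acyclic over a field \cite[Th.\ finitude, 2.16]{SGA}, and this property survives smooth pullback. Hence $\cK$ is universally locally acyclic over $P^k$ outside $\Crit$.

Restrict to a strictly henselian trait mapping to $U$, with closed point $s$. The complex $\Phi$ of vanishing cycles is supported on $\Crit_s$. The restriction of $\cK[n+c]$ to each fibre is semiperverse, and nearby cycles preserve semiperversity \cite[4.4.2]{BBD}. Hence
\[
\dim{\rm supp}\,\mathcal H^a(\Phi)\le\min(n-\rho,\ n+c-a).
\]
It follows that $H^r(P,\mathcal H^a(\Phi))=0$ for $r>(n-\rho)+(n+c-a)$, and so $H^i(P,\Phi)=0$ for $i>2n-\rho+c$.

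Since $P$ is proper, all specialization maps of $\mathcal R^i$ on $U$ are bijective in the stated range. The same argument applies with coefficients in $\Z/\ell^\nu$, where this property characterizes locally constant sheaves, and the lemma follows on passing to the limit.
\end{proof}

\subsection{Short sums of characters}
We fix an isomorphism $\Ql\simeq\mathbb C$.

\begin{lemma}\label{short}
There is a linear combination $R$ of at most $M$ characters of $P^k(\F_q)$, with coefficients of size at most $M$, such that $|\cP(s)-R(s)|\le Mq^{-\rho/2}$ for all $s\in U(\F_q)$.
\end{lemma}

\begin{proof}
A point of $[\bG_j]/\widehat\sA_j^\times$ comes from at most $4^{g_X}$ modules with given reduced norm. By \eqref{count}, the function $\cP(s)$ is therefore a linear combination, with coefficients bounded by $1$, of $q^{O(\lambda)}$ functions $|Z_s(\F_q)|/|P(\F_q)|$. It suffices to treat one of these.

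Apply the Grothendieck--Lefschetz formula. The Frobenius eigenvalues on $H^i_c(Z_s,\Ql)$ have size at most $q^{i/2}$ by Deligne \cite{De}. By Proposition \ref{betti} and \eqref{weil}, the degrees $i\le2n-\rho+c+1$ contribute at most $Mq^{-\rho/2}$.

For larger $i$, Lemma \ref{lisse}, \eqref{Ubig} and Zariski--Nagata purity show that $\mathcal R^i|_U$ extends to a lisse sheaf on $P^k$. The total rank of these sheaves is at most $C^m$. Consider an irreducible constituent. The geometric fundamental group of $P^k$ is abelian, so it acts through a sum of characters, which Frobenius permutes transitively.

If more than one character occurs, the Frobenius element at any $\F_q$-point fixes no isotypic component and has trace zero. Otherwise the constituent has rank one. By Lang's class field theory, its trace function is then $\beta\psi(s)$, with $\psi$ a character of $P^k(\F_q)$. Evaluating at $0\in U$ gives $|\beta|\le q^{n+c/2}\le M|P(\F_q)|$.
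\end{proof}

\subsection{Completion of the proof}
Each $f_j^+$ is a linear combination of $q^{O(\lambda)}$ characters $\eta\circ\Nrd$, with bounded coefficients. So $\cP^+$ is such a combination of characters of $P^k(\F_q)$. Put $\Delta=\cP-\cP^+$ and write
\[
R-\cP^+=\sum_{\psi\in\Lambda}c_\psi\psi,\qquad|\Lambda|\le M .
\]
The difference of these two functions is $\cP-R$. By Lemma \ref{short} it is at most $Mq^{-\rho/2}$ on $U(\F_q)$ and at most $M$ everywhere. By \eqref{Ubig} its mean absolute value is at most $Mq^{-\rho/2}$. Hence
\begin{equation}\label{coeff}
|c_\psi|\le|\widehat\Delta(\psi)|+Mq^{-\rho/2}.
\end{equation}

Let $\widehat f_j$ denote the Fourier transform of $t\mapsto f_j(\cM_j(t))$ on $P(\F_q)$. For $\psi=(\psi_1,\dots,\psi_k)$, the coefficient $\widehat\cP(\psi)$ equals $\prod_j\widehat f_j(\psi_j)$ if $\prod_j\psi_j=1$, and it vanishes otherwise. The same holds for $\cP^+$.

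By \S\ref{prym}, each Fourier coefficient of $f_j-f_j^+$ is, up to phases, a sum of at most $2\cdot4^{g_X}$ periods $\int_{[\bT]}(f_j-f_j^+)\chi$, with $\chi$ a character of $\Cl$. Proposition \ref{duke} therefore gives $|\widehat\Delta(\psi)|\le Mq^{-m/2}$ for all $\psi$. Since $0\in U$, we conclude from \eqref{coeff} that
\[
|\Delta(0)|\le\sum_{\psi\in\Lambda}|c_\psi|+Mq^{-\rho/2}\le C^mq^{O(\lambda)-\varepsilon d/2}.
\]
This proves Theorem \ref{thm4}. \qed

\appendix

\section{Twisted periods on a single factor}

We record the twisted form of Duke's theorem with the uniformity used above. The argument is the standard one; compare \cite{ELMV} for number fields. We take $k=1$ and drop the index.

\begin{prop}\label{duke}
If $f$ has complexity at most $\lambda$ and $\chi$ is a character of $\Cl$, then
\[
\Big|\int_{[\bT]}(f-f^+)(t)\chi(t)\,dt\Big|\le C^mq^{O(\lambda)-m/2}.
\]
\end{prop}

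\begin{proof}
If $B$ is split, cusp forms of level $\nf$ are supported on points of height $O(\lambda)$ \cite{Ha}. If $B$ is a division algebra, every point has height $O(\lambda)$, since a line subbundle of positive degree in an order would consist of elements of reduced norm zero. By \eqref{count}, the cuspidal space of level $\nf$ has dimension $q^{O(\lambda)}$.

In the split case there is also a continuous spectrum. It is parametrized by the $q^{O(\lambda)}$ circles of unitary idele class characters $\omega$ of conductor at most $\nf$, with multiplicities and Plancherel measure of size $q^{O(\lambda)}$. Since $\|f\|_2\le1$, by Cauchy--Schwarz it suffices to prove the bound for the automorphic form attached to a factorizable unit vector $\phi$ of level $\nf$.

By \cite{Dr,De}, each $L$-function below is a product of $O(m+\lambda)$ factors $1-\beta q^{-s}$ with $|\beta|\le q^{1/2}$, divided by $O(1)$ such factors with $|\beta|\in\{1,q\}$. So its value at $1/2$, and the reciprocal of its value at $1$, are at most $C^{m+\lambda}$. We give the image of $\cO_{E,v}^\times$ in $\bT(F_v)$ volume one. Let $S$ be the set of the $O(m+\lambda)$ places that divide $\nf$ or ramify in $B$ or $E$.

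Suppose that $\phi$ is cuspidal, with Jacquet--Langlands lift $\Pi$. Waldspurger's formula over $F$ \cite{CW} reads
\[
\Big|\int_{[\bT]}\phi\chi\Big|^2=c_F\,q^{-m}\frac{L(1/2,\Pi\times\chi)}{L(1,\eta_E)^2L(1,\Ad\Pi)}\prod_{v\in S}\alpha_v .
\]
Here $\eta_E$ is the character of $E/F$, the constant $c_F\le q^{O(\lambda)}$ comes from the normalization of measures, and
\[
\alpha_v=\frac{L_v(1,\eta_E)L_v(1,\Ad\Pi)}{\zeta_v(2)L_v(1/2,\Pi\times\chi)}\int_{\bT(F_v)}\langle t\phi_v,\phi_v\rangle\chi_v(t)\,dt .
\]
The local $L$-factors are of size $\asymp1$ by temperedness. If $E_v$ is a field, the integral is at most $2$. Otherwise $\bT(F_v)$ translates a line through the vertex $\sO_v$. For a translation by $r$ steps, the matrix coefficient is at most $q_v^{O(\ord_v\nf)}(r+1)q_v^{-r/2}$ by \cite{CHH}. Hence $\prod_{v\in S}|\alpha_v|\le C^mq^{O(\lambda)}$, and the bound follows.

Now let $\phi$ be a section induced from $\omega$. Identify $F^2$ with $E$. After a translation by $\bT(\A)$, we have $\sO=\mathcal End(\pi_*\cO_Y)$. Since $\bT(F)$ acts simply transitively on $\mathbb P^1(F)$, the period of the Eisenstein series unfolds, for ${\rm Re}\,s>1$, to
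\[
\frac1{|\Cl|}\int_{\bT(\A)}\phi_s(t)\chi(t)\,dt .
\]
As $\pi_*\cO_Y$ has degree $-m$, this integral is, up to a phase, $q^{ms}$ times a product of local Tate integrals. For $v\nmid\nf$ they equal $L_v(s,\bar\chi\cdot\omega\circ\Nm)/L_v(2s,\omega^2)$. For $v\mid\nf$ they converge when ${\rm Re}\,s>0$, and on ${\rm Re}\,s=1/2$ they are at most $q_v^{O(\ord_v\nf)}$, by comparison with the spherical integral. Continuing to $s=1/2$ and using \eqref{weil} gives the claim.
\end{proof}

\end{document}
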